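\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathsf A}
\newcommand{\dd}{\mathsf d}
\newcommand{\Lie}{\mathscr L}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Rotating elastica and the vortex filament conjecture]{Rotating elastica and the vortex filament conjecture in the incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortex filament conjecture asks for solutions of the Euler equations in $\R^3$ whose vorticity stays concentrated near a given curve moving by the binormal flow. It has been established for lines, circles and helices, where a continuous symmetry makes the problem two-dimensional. We prove it for the embedded wavelike elastica, periodic plane curves of non-constant curvature that rotate rigidly under the binormal flow. These appear to be the first cases with no continuous symmetry. The solutions are smooth and their vorticity is supported in a tube of radius about $\ve$. They follow the curve for a time independent of $\ve$, during which it makes a number of turns of order $|\log\ve|$.
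\end{abstract}

\maketitle

\section{Introduction}

The vorticity $\omega=\curl u$ of an ideal incompressible fluid in $\R^3$ satisfies
\begin{equation}\label{euler}
\omega_t+u\cdot\nabla\omega=\omega\cdot\nabla u,\qquad
u(x)=\frac1{4\pi}\int_{\R^3}\frac{\omega(x')\times(x-x')}{|x-x'|^3}\,dx'.
\end{equation}
Da Rios \cite{darios} found formally that a vortex tube of small radius $\ve$ moves along its binormal with a speed of order $|\log\ve|$. If the circulation is $4\pi$ and $\tau=|\log\ve|\,t$, his law for the centre curve $\Gamma(\tau)$, parametrized by arclength, is the \emph{binormal flow}
\begin{equation}\label{bin}
\gamma_\tau=\gamma_s\times\gamma_{ss}.
\end{equation}
Given an embedded solution of \eqref{bin}, the \emph{vortex filament conjecture}, as formulated in \cite{ddmw}, asks for true solutions of \eqref{euler} such that
\begin{equation}\label{conv}
\omega_\ve(\cdot,|\log\ve|^{-1}\tau)\rightharpoonup4\pi\,\delta_{\Gamma(\tau)}\mathbf t_{\Gamma(\tau)}\quad\text{as }\ve\to0,
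\end{equation}
where $\mathbf t$ is the unit tangent. Jerrard and Seis \cite{js} derived \eqref{bin} under the assumption that suitable concentration persists.

The straight line is elementary, and the circle is due to Fraenkel \cite{fraenkel}. D\'avila, del Pino, Musso and Wei \cite{ddmw} proved the conjecture for helices and for polygons of helices. Later work provides helices with compactly supported cross-sections \cite{cw,am}, clusters of helices \cite{gm,amy}, the evolution of concentrated helical data \cite{dlm,gz}, and the long-time dynamics of rings \cite{gjz,ghh}. All these flows are axisymmetric or helical, so they are governed by an equation in two space variables. As far as we know, \eqref{conv} has not been proved for any curve of non-constant curvature; see the recent accounts in \cite{amy,djmw,dmv}.

\medskip
Hasimoto \cite{hasimoto} observed that Euler's elastica rotate rigidly under \eqref{bin}. Given $a>0$ and $0<p<1$, let
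\[
\vartheta''+a^2\sin\vartheta=0,\qquad\vartheta(0)=0,\quad\vartheta'(0)=2ap,
\]
and define the \emph{wavelike elastica}
\begin{equation}\label{elastica}
\gamma_0(s)=\Big(-a^{-2}\vartheta'(s),\ 0,\ \int_0^s\cos\vartheta\Big).
\end{equation}
Its tangent, normal and signed curvature are
\[
\mathbf t_0=(\sin\vartheta,0,\cos\vartheta),\qquad\mathbf n_0=e_2\times\mathbf t_0,\qquad\kappa_0=\vartheta'=2ap\,{\rm cn}(as).
\]
In terms of the complete elliptic integrals of modulus $p$,
\begin{equation}\label{period}
\gamma_0(s+\ell)=\gamma_0(s)+\lambda e_3,\qquad\ell=\frac4a\,{\rm K}(p),\quad\lambda=\frac4a\big(2{\rm E}(p)-{\rm K}(p)\big).
\end{equation}
Let $Q_\theta$ be the rotation by the angle $\theta$ about the $x_3$-axis. Since $\kappa_0=-a^2\gamma_0\cdot e_1$, the curves $\Gamma(\tau)$ parametrized by $Q_{-a^2\tau}\gamma_0$ solve \eqref{bin}. We assume throughout that $\gamma_0$ is embedded and $\lambda>0$. This holds, for instance, whenever $p\le1/\sqrt2$. No one-parameter group of rigid motions preserves $\gamma_0$.

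Our main result is the conjecture for these curves.

\begin{theorem}\label{teo1}
Let $\Gamma(\tau)$ be as above. There are $c,C>0$ such that for every small $\ve>0$ there is a $C^\infty$ solution $\omega_\ve$ of \eqref{euler} in $\R^3\times[-c,c]$, $\lambda$-periodic in $x_3$, with the following properties.
\begin{enumerate}
\item There is a plane curve $\gamma_\ve$ with $\|\gamma_\ve-\gamma_0\|_{C^2}\le C/|\log\ve|$ such that $\omega_\ve(\cdot,t)$ is supported within distance $\ve+C\ve^2$ of $Q_{-a^2|\log\ve|t}\,\gamma_\ve$. Moreover $|\omega_\ve|\le C\ve^{-2}$.
\item For every compactly supported Lipschitz field $\varphi$,
\[
\sup_{|\tau|\le c|\log\ve|}\Big|\int_{\R^3}\omega_\ve(x,|\log\ve|^{-1}\tau)\cdot\varphi\,dx-4\pi\int_{\Gamma(\tau)}\varphi\cdot\mathbf t\,ds\Big|\le\frac{C_\varphi}{|\log\ve|}.
\]
\end{enumerate}
In particular, \eqref{conv} holds for all $\tau\in\R$.
\end{theorem}

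Theorem \ref{teo1} follows from a statement about an open set of vortex patches. Let $B\subset\R^2=\mathbb C$ be the unit disc. A \emph{tube} is an orientation-preserving bi-Lipschitz map $X:\overline B\times\R\to\R^3$ of class $C^{1,1/2}$ with $X(y,s+\ell)=X(y,s)+\lambda e_3$. Its vorticity is defined by
\begin{equation}\label{tube}
\omega\circ X=\frac{4X_s}{\det\nabla X},\qquad\omega=0\ \text{ outside }\DD=X(B\times\R).
\end{equation}

\begin{theorem}\label{teo2}
There are $c,\mu>0$ and, for every small $\ve$, a tube $X_*$ of radius $\ve+O(\ve^2)$ around $\gamma_\ve$ with the following property. Let $X_0$ be any tube with $\|X_0-X_*\|_{H^3}\le e^{-5\mu/\ve}$, the norm being taken over one period. Then for $|t|\le c$ equation \eqref{euler} has a solution with Lipschitz velocity whose vorticity is that of a tube $X(t)$, with $X(0)=X_0$ and
\[
\big\|X(t)(y,s)-Q_{-a^2|\log\ve|t}\,X_*(e^{2it/\ve^2}y,s)\big\|_{H^3}\le e^{-\mu/\ve}.
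\]
\end{theorem}

The perturbation need not have any symmetry besides periodicity.

The main difficulty is that the core turns about $\ve^{-2}$ times, so the usual stability estimate loses a factor $e^{C/\ve^2}$. Some growth is expected, since formal asymptotics predict a curvature instability with rate of order $\ve^{-1}$ \cite{fh}. The proof balances two facts. First, there is a rigidly rotating tube that solves the equations up to an error $e^{-c/\ve}$ (Sections \ref{s3}--\ref{s5}). Second, its core moves almost like a solid body, and this reduces the loss to $\ve^{-C}e^{C|t|/\ve}$ (Section \ref{s6}).

We do not prove the conjecture for general curves. Reflection across the plane of the curve makes the angular averages of the radial and axial equations in the core vanish. For a non-planar motion these equations govern the axial flow caused by uneven stretching, which we do not control. Also, unlike the helices of \cite{ddmw}, our solutions are constructed on a bounded interval of $t$, and they keep their form only approximately.

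\medskip
For the Gross--Pitaevskii equation, the conjecture was recently proved for all closed curves \cite{djmw}, also by combining an accurate approximation with a linear estimate. There, errors of any algebraic order suffice. Several of our tools are classical: the Euler equations as an analytic Lagrangian ODE \cite{serfati}, isovortical variations \cite{ak}, exponential accuracy in averaging \cite{neishtadt}, and tangential regularity of patches \cite{chemin,gsr}. For the linear stability of straight vortex columns see \cite{gs}, and for curved viscous filaments see \cite{fiv}.

\section{Solutions with vorticity in a tube}\label{s2}

We use two standard facts about the Newtonian potential of a compactly supported function $f$. Here $\OO$ is a bounded domain in $\R^2$ or $\R^3$.

\begin{enumerate}
\item[(P1)] If $\pp\OO$ is $C^{1,\alpha}$ and $f\in C^\alpha(\overline\OO)$ is extended by zero, then $\nabla\Delta^{-1}f$ is Lipschitz and its gradient is $C^\alpha$ up to $\pp\OO$ on either side \cite[Main Lemma]{mov}. The constant depends on the size and $C^{1,\alpha}$ character of $\OO$, and can be taken uniform for $\alpha\in[\frac14,\frac12]$.
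\item[(P2)] If $\pp\OO$ is smooth and $f$ is $C^{j,1/2}$, or $H^j$, on either side of $\pp\OO$, then $\nabla\Delta^{-1}f$ is locally $C^{j+1,1/2}$, or $H^{j+1}$, on either side, with the corresponding estimate. This is regularity for the transmission problem \cite{lu}.
\end{enumerate}

Viewed as a two-form, the vorticity \eqref{tube} is the image under $X$ of $4\,dy_1\wedge dy_2$. It is divergence free and has flux $4\pi$. Its velocity $u$ is Lipschitz by (P1), and $u\circ X$ equals
\begin{equation}\label{F}
F[X](y,s)=\frac1\pi\int_\R\int_B\frac{X_s(y',s+h)\times\dd}{|\dd|^3}\,dy'\,dh,
\end{equation}
where $\dd=X(y,s)-X(y',s+h)$. If a family of tubes satisfies
\begin{equation}\label{ode}
X_t=F[X],
\end{equation}
then this two-form is transported by $u$, so $\omega$ solves \eqref{euler}.

Consider a straight tube $X=(y+Z_\perp(y),\,s+Z_3(y))$, with $Z_\perp=Z_1+iZ_2$. Integration in $h$ shows that $F[X]$ is horizontal and equal to
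\begin{equation}\label{F2}
\frac{2i}\pi\int_B\frac{dy'}{\overline{y+Z_\perp(y)-y'-Z_\perp(y')}}=2iy-2i\,\mathcal CZ_\perp+O(Z^2).
\end{equation}
Here
\[
\mathcal Cf=\overline{\mathcal S(1_Bf)}\big|_B,\qquad\mathcal Sf(y)=-\frac1\pi\,{\rm p.v.}\!\int\frac{f(y')}{(y-y')^2}\,dy',
\]
and we have used that $\mathcal S1_B=0$ in $B$. The Beurling transform $\mathcal S$ is unitary on $L^2(\mathbb C)$ and satisfies $\mathcal S\bar\pp=\pp$. The case $Z=0$ is the Rankine vortex.

We call a map between Banach spaces \emph{analytic} if it is locally a series of bounded multilinear maps whose norms grow at most geometrically. Such a map extends holomorphically to the complexified spaces.

\begin{lemma}\label{analytic}
Let $\OO\subset\R^3$ be smooth and bounded, and let $(\mathcal E^1,\mathcal E^0)$ be either $(C^{5,1/2},C^{4,1/2})$ or $(H^3,H^2)$ on $\OO$. The operator $f\mapsto W$ given by
\[
W(x)=\int_\OO\frac{Y(x)-Y(x')}{4\pi|Y(x)-Y(x')|^3}\,f(x')\,dx'
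\]
is bounded from $\mathcal E^0$ to $\mathcal E^1$, and it depends analytically on $Y\in\mathcal E^1$ near the identity.
\end{lemma}

\begin{proof}
Extend $Y-{\rm id}$ by a bounded linear operator to a function supported in a fixed ball. Then $W=w\circ Y$, where $w$ decays, is curl free, and has divergence $(1_\OO f/\det\nabla Y)\circ Y^{-1}$. With $H=(\nabla Y)^{-1}-I$ we have $(\nabla w)\circ Y=\nabla W+\nabla W\,H$. Recovering $W$ from its divergence and curl gives
\[
W=\nabla\Delta^{-1}(1_\OO f/\det\nabla Y)+\mathcal K(\nabla W\,H),
\]
where the entries of $\mathcal K$ are fixed combinations of the operators $\pp_i\Delta^{-1}$. For small $H$ there is only one decaying solution with $\nabla W\in L^2$, and it is given by the Neumann series. By (P2) this series converges in $\mathcal E^1$ on either side of $\pp\OO$, within a slightly larger ball. Finally, $H$ and $1/\det\nabla Y$ are power series in $\nabla Y-I$, and $\mathcal E^0$ is an algebra.
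\end{proof}

\section{Equation \eqref{ode} in a rotating frame}\label{s3}

Write $L=|\log\ve|$ and $\pp_\theta=y_1\pp_{y_2}-y_2\pp_{y_1}$. The map $F$ commutes with rotations of space and with rotations of $y$. Hence $Q_{-a^2Lt}X(t)(e^{2it/\ve^2}y,s)$ solves \eqref{ode} exactly when
\begin{equation}\label{S}
X_t=S[X]:=F[X]-2\ve^{-2}\pp_\theta X+a^2L\,e_3\times X.
\end{equation}
We look for an almost stationary solution of the form
\begin{equation}\label{ansatz}
X(y,s)=\gamma(s)+\ve\A(s)\big(y+Z(y,s)\big),\qquad\gamma=\gamma_0+\phi\,\mathbf n_0.
\end{equation}
Here $\phi$ and $Z$ are $\ell$-periodic, and $y$ stands for $(y_1,y_2,0)$. The rotation matrix $\A$ has columns $\mathbf n,e_2,\mathbf t$, where $\mathbf t=\gamma'/|\gamma'|$ and $\mathbf n=e_2\times\mathbf t$.

Let $\Sigma_j$ be the reflection $x_j\mapsto-x_j$. We require that $\phi$ be even and that
\begin{equation}\label{symZ}
Z(\bar y,s)=\Sigma_2Z(y,s),\qquad Z(y,-s)=\Sigma_3Z(y,s).
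\end{equation}
Then $X$ also satisfies \eqref{symZ}. Since $\Sigma_jv\times\Sigma_jw=-\Sigma_j(v\times w)$, the function $G=\A^TS[X]$ satisfies
\begin{equation}\label{symG}
G(\bar y,s)=-\Sigma_2G(y,s),\qquad G(y,-s)=\Sigma_3G(y,s).
\end{equation}

\begin{prop}\label{approx}
There is $\mu>0$ such that for every small $\ve$ there is a tube $X_*$ of the form \eqref{ansatz} with
\[
\|\phi\|_{C^j}\le C_j/L\ \text{ for all }j,\qquad\|Z\|_{C^5}\le C\ve,\qquad\|S[X_*]\|_{C^5}\le e^{-5\mu/\ve}.
\]
\end{prop}

The curve $\gamma_\ve$ in the theorems is the centre curve $\gamma$ of $X_*$. We prove the proposition in the next two sections.

\section{Construction of an approximate solution}\label{s4}

For complex vectors, $|v|^2$ will mean $v\cdot v$. We fix $\sigma>0$ so small that $\gamma_0$ extends holomorphically to $|{\rm Im}\,s|\le3\sigma$, with bounded derivatives, and such that on this strip
\begin{equation}\label{chord}
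{\rm Re}\,\big(h^{-2}|\gamma_0(s+h)-\gamma_0(s)|^2\big)\ge c>0\quad\text{for all real }h\ne0.
\end{equation}
This is possible because $\gamma_0$ is analytic, embedded and periodic with $\lambda>0$.

For an $\ell$-periodic function of $s$ with values in a Banach space, we set
\[
\|f\|=\sum_{k\in\frac{2\pi}\ell\Z}e^{\sigma|k|}\,|\hat f_k|.
\]
For functions of $(y,s)$ the Banach space is $E=C^{5,1/2}(\overline B)$. A bounded multilinear map acts on such series with no greater norm. Therefore products and analytic maps can be estimated in $\|\cdot\|$ just as in the underlying space. In this section $O(\cdot)$ refers to this norm.

Let $\langle k\rangle=(1+k^2)^{1/2}$, and let $\Lambda$ be the Fourier multiplier with this symbol. We put
\[
\mathsf L=L-\log\Lambda,\qquad\|\phi\|_*=\|\Lambda^2\mathsf L\phi\|.
\]
Let $\Pi$ be the projection onto the frequencies $|k|\le\delta/\ve$. We work in the complex ball
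\[
\mathcal B=\{(\phi,Z)\text{ in the range of }\Pi,\ \phi\text{ even},\ Z\text{ satisfies }\eqref{symZ},\ \|\phi\|_*<M,\ \|Z\|<M\ve\}.
\]
The parameters are fixed in this order: $M$ large, $R$ large, $\delta$ small, $\ve$ small. Constants do not depend on them, except as shown by a subscript.

The function $x\log(1/\ve x)$ increases on $[1,2\delta/\ve]$. Taking $|\log2\delta|\ge M^2$, we find in $\mathcal B$
\begin{equation}\label{phi}
\|\Lambda\phi\|\le\frac ML,\qquad\|\Lambda^2\phi\|\le\frac M{|\log2\delta|}\le\frac1M,\qquad\|\ve Z_s\|\le\delta\|Z\|.
\end{equation}
Hence $\gamma',\gamma'',\A,\A'$ are $O(1)$, and $|\gamma'|=1+O(M/L)$. Up to constants, all these bounds persist when $\sigma$ is replaced by $\sigma+\ve$, because $e^{\ve|k|}\le2$ on the range of $\Pi$. We denote by $X^0$ the map \eqref{ansatz} with $Z=0$.

\medskip
Let $\chi$ be an even cut-off, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. We split \eqref{F} into a near part, with weight $\chi(h/R\ve)$, and a far part. The near part equals $\ve^{-1}\A(s)G_R(Y_s)$, where
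\[
Y_s(y,\eta)=\ve^{-1}\A(s)^T\big(X(y,s+\ve\eta)-\gamma(s)\big)
\]
and $G_R(Y)$ is the integral \eqref{F} for $Y$, at the section $\eta=0$, with weight $\chi(h/R)$. Choose a smooth domain $\OO_R$ between $B\times(-2R,2R)$ and $B\times(-3R,3R)$. By Lemma \ref{analytic}, $G_R:C^{5,1/2}(\overline{\OO_R})\to E$ is analytic near the identity. Taylor's formula gives
\begin{equation}\label{Y}
\begin{aligned}
Y^0_s&=(y,|\gamma'(s)|\eta)+O_R(\ve),\\
Y_s&=Y^0_s+Z(y,s)+O_R\big((\delta+\ve)\|Z\|\big),
\end{aligned}
\end{equation}
in the norm built on $C^{5,1/2}(\overline{\OO_R})$. Indeed, each $\eta$-derivative of $e^{ik\ve\eta}$ costs a factor $\ve|k|$, which is absorbed by the extra weight $e^{\ve|k|}$.

In the far part we fix $y'$ and $h$. Then $\dd=\gamma_0(s)-\gamma_0(s+h)+O(|h|M/L+\ve)$. By \eqref{chord} and the binomial series, there is a fixed $R_0$ such that
\begin{equation}\label{far}
\dd=O(|h|),\qquad|\dd|^{-1}=O(|h|^{-1})\qquad\text{for }|h|\ge R_0\ve.
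\end{equation}
These formulas define $F[X]$ holomorphically on $\mathcal B$. For real $(\phi,Z)$ they show that $X$ is a tube, and they agree with \eqref{F}. In particular the extension does not depend on $R\ge R_0$.

\begin{lemma}\label{E1}
$F[X^0]=2\ve^{-2}\pp_\theta X^0+|\gamma'|^{-3}\gamma'\times\mathsf L\gamma''+O(1)$.
\end{lemma}

\begin{proof}
Take $R=R_0$. For each $s$, compare $X^0$ with the straight tube $\gamma(s)+h\gamma'(s)+\ve\A(s)y$. By \eqref{F2}, the velocity of the latter is $2\ve^{-2}\pp_\theta X^0$. By \eqref{Y}, the two near parts differ by $O(1)$. By \eqref{far}, the range $|h|\ge h_0$ contributes $O(1)$ for any fixed $h_0>0$.

Let $R_0\ve\le|h|\le h_0$, and set $w=\ve\A(s)(y-y')$. The integrand of the straight tube is $\gamma'\times w\,|w-h\gamma'|^{-3}$. For $X^0$ we have
\[
\dd=\gamma(s)-\gamma(s+h)+w+O(\ve|h|),\qquad X^0_s(y',s+h)=\gamma'(s+h)+O(\ve).
\]
We use the identity $h\gamma'(s+h)+\gamma(s)-\gamma(s+h)=h^2I_h$, where $I_h=\int_0^1b\,\gamma''(s+bh)\,db$. For $h_0$ small and $R_0$ large, we obtain
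\begin{align*}
X^0_s\times\dd&=\gamma'\times w+h^2\gamma'\times I_h+O(\ve|h|+|h|^3),\\
|\dd|^{-3}&=|w-h\gamma'|^{-3}+O(h^{-2})=|h|^{-3}|\gamma'|^{-3}+O(h^{-2}+\ve h^{-4}).
\end{align*}
The two integrands therefore differ by $|\gamma'|^{-3}\gamma'\times I_h/|h|+O(1+\ve h^{-2})$. The error integrates to $O(1)$. Replacing the smooth cut-off by the condition $|h|\ge\ve$ also costs $O(1)$.

Finally, $\int_{\ve\le|h|\le h_0}I_h\,dh/|h|$ is obtained from $\gamma''$ by the multiplier
\[
2\int_\ve^{h_0}\frac{dh}h\int_0^1b\cos(bkh)\,db=\log\frac1{\ve\langle k\rangle}+O(1+\ve|k|).
\]
This holds because the inner integral is both $\frac12+O(k^2h^2)$ and $O(1/|kh|)$.
\end{proof}

\begin{lemma}\label{E2}
We have
\[
\ve\A^T\big(F[X]-F[X^0]\big)=(-2i\,\mathcal CZ_\perp,0)+O(R^{-1}\|Z\|)+O_R\big((\delta+M/L)\|Z\|\big).
\]
\end{lemma}

\begin{proof}
Passing from $X^0$ to $X$ changes $\dd$ by $O(\ve\|Z\|)$ and $X_s$ by $O(\|Z\|)$. By \eqref{far}, the far integrand changes by $O(\|Z\|h^{-2})$. So the far part contributes $O(\|Z\|/R)$ to the left-hand side. By \eqref{Y} and analyticity, the near part contributes
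\[
DG_R({\rm id})\,Z(\cdot,s)+O_R\big((\delta+M/L)\|Z\|\big).
\]
The same far estimate for straight tubes shows that $DG_R({\rm id})$, acting on functions of $y$ alone, differs from the linear term in \eqref{F2} by an operator of norm $O(1/R)$ on $E$.
\end{proof}

The operator $Z\mapsto i\,\mathcal CZ_\perp$ is real-linear on $\R^3$-valued functions. On $\mathcal B$ we use its complex-linear extension.

\begin{lemma}\label{E3}
Let $V=\kappa_0^2+a^2\cos\vartheta$ and $\mathcal J\phi=\mathsf L\phi''+LV\phi$. Then
\[
|\gamma'|^{-3}\gamma'\times\mathsf L\gamma''+a^2L\,e_3\times\gamma=(\mathcal J\phi)\,e_2+O(1).
\]
\end{lemma}

\begin{proof}
Both terms on the left are parallel to $e_2$. Put $\beta=\|\Lambda\phi\|\,\|\Lambda^2\phi\|$, so that $L\beta\le1$ by \eqref{phi}. We have
\[
\gamma'=(1-\kappa_0\phi)\mathbf t_0+\phi'\mathbf n_0,\qquad
\gamma''=-(\kappa_0'\phi+2\kappa_0\phi')\mathbf t_0+(\kappa_0-\kappa_0^2\phi+\phi'')\mathbf n_0.
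\]
Since $\kappa_0+a^2\gamma_0\cdot e_1=0$, it follows that
\begin{equation}\label{lin}
e_2\cdot|\gamma'|^{-3}\gamma'\times\gamma''+a^2\gamma\cdot e_1=\phi''+V\phi+O(\beta).
\end{equation}
The commutator of $\log\Lambda$ with $\mathbf n_0$ is bounded, because $|\log\langle k+j\rangle-\log\langle k\rangle|\le C\langle j\rangle$. Thus $(\log\Lambda)\gamma''=\mathbf n_0(\log\Lambda)\phi''+O(1)$. As $\log\langle k\rangle\le L$ on the range of $\Pi$,
\[
e_2\cdot|\gamma'|^{-3}\gamma'\times(\log\Lambda)\gamma''=(\log\Lambda)\phi''+O(1+L\beta).
\]
Subtracting this from $L$ times \eqref{lin} gives the result.
\end{proof}

We now collect the three lemmas and note that $L\,e_3\times(X-\gamma)=O(\ve L)$. Given $M$, we choose $R$, $\delta$ and $\ve$ so that the error in Lemma \ref{E2} is at most $\ve$. The outcome is
\begin{equation}\label{system}
\ve\A^TS[X]=-\mathcal TZ+\ve(\mathcal J\phi)e_2+\mathcal N(\phi,Z),\qquad\|\mathcal N\|\le C_0\ve,
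\end{equation}
where
\[
\mathcal TZ=2\big(\pp_\theta Z_\perp+i\,\mathcal CZ_\perp,\ \pp_\theta Z_3\big).
\]
The map $\mathcal N$ is holomorphic on $\mathcal B$ and satisfies \eqref{symG}. The constant $C_0$ does not depend on $M$.

\section{Solving the system for the core and the curve}\label{s5}

\begin{lemma}\label{core}
Let $G\in E$ satisfy $G(\bar y)=-\Sigma_2G(y)$ and $\int_BG=0$. There is a solution $Z=\mathcal T^{-1}G$ of $\mathcal TZ=G$, linear in $G$, with $Z(\bar y)=\Sigma_2Z(y)$ and $|Z|_E\le C|G|_E$. The components $Z_\perp$ and $Z_3$ depend only on $G_\perp$ and $G_3$ respectively.
\end{lemma}

\begin{proof}
Let $N=-i\pp_\theta$. A multiplier in $N$ with square-summable symbol is an average of rotations against an integrable function, so it is bounded on $E$. As $G_3$ is odd in $y_2$, we can take $Z_3=(2iN)^{-1}G_3$.

It remains to solve $(N+\mathcal C)Z_\perp=f:=G_\perp/2i$. Here $f$ has mean zero, and $f(\bar y)=\overline{f(y)}$ means that its angular Fourier coefficients are real. The operator $\mathcal C$ preserves this class and is bounded on $E$ by (P2). It maps the angular mode $n$ to the mode $2-n$, so $\mathcal CN=(2-N)\mathcal C$.

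Let $P$ be the orthogonal projection of $L^2(B)$ onto the antiholomorphic functions. If $Pf=0$, then $\mathcal S(1_Bf)$ vanishes outside $B$, and unitarity gives $\mathcal C^2f=f$. On the other hand, $(j+1)1_B\bar y^j$ is the $\bar\pp$-derivative of the function equal to $\bar y^{j+1}$ in $B$ and to $y^{-j-1}$ outside. So $\mathcal C\bar y^j=0$. Hence $\mathcal C^2=1-P$, which shows that $P$ is bounded on $E$ and that
\[
(N+\mathcal C)(2-N-\mathcal C)=P-(N-1)^2.
\]

Write $f=f_1+Pf+f_2$, where $f_1$ is the mode $N=1$. Then $Pf_2=0$, and $Pf$ contains only modes $N\le-1$. Moreover $1_Bf_1=\bar\pp\psi$ with $\psi$ real, radial and compactly supported, so $\mathcal Cf_1=f_1$. The required solution is
\[
Z_\perp=\tfrac12f_1+(2-N-\mathcal C)\Big[\frac1{N(2-N)}\,Pf-\frac1{(N-1)^2}\,f_2\Big].\qedhere
\]
\end{proof}

\begin{lemma}\label{curve}
For small $\ve$ and every even $f=\Pi f$, there is a unique even $\phi=\Pi\phi$ with $\Pi\mathcal J\phi=f$. It satisfies $\|\phi\|_*\le C\|f\|$, with $C$ independent of $\delta$ and $\ve$.
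\end{lemma}

\begin{proof}
We first show that $\phi''+V\phi=0$ has no nonzero even $\ell$-periodic solution. By \eqref{lin}, this equation is the linearization of the elastica equation. Its even solutions are therefore the multiples of $\phi_0=\pp_p\gamma_0\cdot\mathbf n_0$, for which $\phi_0(0)=-2/a$. Differentiating \eqref{period} gives
\[
\phi_0(s+\ell)=\phi_0(s)-(\pp_p\lambda)\sin\vartheta(s).
\]
Since ${\rm E}$ decreases and ${\rm K}$ increases, $\pp_p\lambda<0$. So $\phi_0$ is not $\ell$-periodic.

For $\psi=\Lambda^2\mathsf L\phi$ the equation reads
\[
-\psi+\Pi(\Lambda^{-2}+Vm_\ve)\psi=f,\qquad
m_\ve(k)=\frac{L\,1_{|k|\le\delta/\ve}}{\langle k\rangle^2\log(1/\ve\langle k\rangle)}.
\]
We have $0\le m_\ve\le\langle k\rangle^{-1}$ and $m_\ve\to\langle k\rangle^{-2}$ pointwise, so the convergence is uniform in $k$. The operator on the left thus converges in norm to
\[
-1+(1+V)\Lambda^{-2}=(\pp_s^2+V)\Lambda^{-2}.
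\]
On even functions this is an injective compact perturbation of $-1$, hence invertible. So the equation is uniquely solvable for small $\ve$, with a uniform bound, and it forces $\psi=\Pi\psi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
By \eqref{symG}, the mean of $\mathcal N$ over $B$ has the form $\nu(s)e_2$, with $\nu$ even. Consider the holomorphic map
\[
(\phi,Z)\longmapsto\big(-\ve^{-1}(\Pi\mathcal J)^{-1}\Pi\nu,\ \ \mathcal T^{-1}\Pi(\mathcal N-\nu e_2)\big).
\]
It respects the symmetries. By \eqref{system} and Lemmas \ref{core} and \ref{curve}, it sends $\mathcal B$ into $\frac14\mathcal B$ once $M$ is a large multiple of $C_0$. By the Cauchy estimate it is a contraction on the closure of $\frac14\mathcal B$. It preserves real functions, so it has a real fixed point. The bounds for $\phi$ and $Z$ follow from \eqref{phi} and the exponential weight.

At the fixed point, \eqref{system} becomes
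\[
\ve\A^TS[X_*]=(1-\Pi)(\ve LV\phi\,e_2+\mathcal N).
\]
The right-hand side has norm at most $CM\ve$ and contains only frequencies $|k|>\delta/\ve$. Hence $\|S[X_*]\|_{C^5}\le CMe^{-\sigma\delta/2\ve}$, and we take $\mu=\sigma\delta/12$.
\end{proof}

\section{The linearized evolution problem}\label{s6}

In this section and the next, we measure $x$ and $s$ in units of $\ve$ and $t$ in units of $\ve^2$, and keep the same letters. Equation \eqref{S} becomes
\[
X_t=S[X]=F[X]-2\pp_\theta X+\varpi\,e_3\times X,\qquad\varpi=a^2\ve^2L,
\]
and we work in $\Omega=\R^2\times(\R/\ve^{-1}\lambda\Z)$. Constants are independent of $\ve$. The derivatives of $X_*$ of orders one to five are bounded. On every $s$-interval of fixed length, $X_*$ is $C^5$-close to a rigid motion.

Let $\DD$, $\omega$ and $u$ be the region, vorticity and velocity of $X_*$. We identify functions of $(y,s)$ with functions on $\DD$, and put
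\[
U=2\pp_\theta X_*,\qquad T=\pp_sX_*,\qquad g=S[X_*].
\]
Then $u=U-\varpi e_3\times x+g$ in $\DD$. The fields $U$ and $T$ are of class $C^4$ and tangent to $\pp\DD$. They commute and preserve the two-form $\omega$, since this is evident in the variables $(y,s)$.

For a vector field $\xi$ on $\DD$, let $|\xi|_j$ be the $H^j$ norm in $(y,s)$ of $\zeta=(\nabla X_*)^{-1}\xi$. For $j\le3$ it is uniformly equivalent to the norm of $H^j(\DD)$. The flow of $U$ is a rotation of $y$, so it acts isometrically.

\begin{lemma}\label{nonlin}
The map $\xi\mapsto F[X_*+\xi]\in H^3$ is holomorphic and bounded by $C/\ve$ on a ball $|\xi|_3<c$.
\end{lemma}

\begin{proof}
Cover one period by $O(1/\ve)$ intervals $|s-s_0|\le1$. On each of them, split \eqref{F} with the weight $\chi((s+h-s_0)/R_0)$, where $R_0$ is large and fixed. After a rigid motion, Lemma \ref{analytic} applies to the near part. In the far part, $|\dd|$ is comparable to $|h|$. There the integrand is holomorphic in $\xi$, with values in the algebra $H^3$ on the interval, and has norm $O(h^{-2})$.
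\end{proof}

Let $\PP$ be the orthogonal projection of $L^2(\Omega)$ onto the divergence-free fields. To first order, displacing the tube by $\xi$ changes its vorticity by $\curl m$ and its velocity by $v$, where
\[
m=1_\DD\,\xi\times\omega,\qquad v=v[\xi]=\PP m.
\]
Therefore $DF[X_*]\xi=\xi\cdot\nabla u+v$, and
\begin{equation}\label{A}
DS[X_*]\xi=\mathcal A\xi+\xi\cdot\nabla g,\qquad\mathcal A\xi:=-[U,\xi]+v[\xi],
\end{equation}
with $[U,\xi]=U\cdot\nabla\xi-\xi\cdot\nabla U$. The map $\xi\mapsto v|_\DD$ is bounded on $L^2$ and, by Lemma \ref{nonlin}, on $H^3$. So $\mathcal A$ generates a group on both spaces. The aim of this section is the following estimate.

\begin{prop}\label{group}
For all $t\in\R$, $\ |e^{t\mathcal A}\xi|_3\le C\ve^{-C}e^{C\ve|t|}\,|\xi|_3$.
\end{prop}

For a compactly supported Lipschitz field $W$ on $\Omega$, we write
\[
\Lie_Wm=W\cdot\nabla m+(\nabla W)^Tm,\qquad\mathsf B_W=\nabla W+(\nabla W)^T-(\dv W)I.
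\]
Thus $\Lie_W$ is the Lie derivative on one-forms.

\begin{lemma}\label{lie}
If $m$ and $\Lie_Wm$ belong to $L^2(\Omega)$ and $v=\PP m$, then
\[
\Lie_Wv=\PP\Lie_Wm+(1-\PP)\mathsf B_Wv,\qquad\int v\cdot\Lie_Wm=\frac12\int v\cdot\mathsf B_Wv.
\]
\end{lemma}

\begin{proof}
Write $v=m-\nabla q$. In $H^{-1}$ we have
\[
\Lie_Wv-\Lie_Wm=-\nabla(W\cdot\nabla q),\qquad\Lie_Wv-\mathsf B_Wv=\curl(v\times W).
\]
Applying $\PP$ to the first identity and $1-\PP$ to the second gives the first formula. It follows that $W\cdot\nabla v\in L^2$ and that $\int v\cdot\Lie_Wm=\int v\cdot\Lie_Wv$. By Friedrichs' lemma, $\int v\cdot(W\cdot\nabla v)=-\frac12\int|v|^2\dv W$. This gives the second formula.
\end{proof}

The next lemma is where we use that the core is almost a solid body. The true velocity has strain of order one just outside the core, but we are free to extend $U$ in a different way.

\begin{lemma}\label{strain}
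The field $U$ has a compactly supported Lipschitz extension such that, for every $\xi\in L^2(\DD)$ and $v=v[\xi]$,
\[
\Big|\int_\Omega v\cdot\mathsf B_Uv\Big|\le C\ve\,\|v\|_{L^2(\Omega)}^2.
\]
\end{lemma}

\begin{proof}
Let $\rho(x)$ be the distance to the rescaled centre curve. Normal coordinates are valid for $\rho\le2c_1/\ve$, with $c_1>0$ fixed. Let $\bar x$ be the nearest point on the curve, let $\mathbf t$ be the tangent at $\bar x$, and set
\[
U^0=2\chi(\ve\rho/c_1)\;\mathbf t\times(x-\bar x).
\]
The curvature is $O(\ve)$, so $\nabla U^0$ is antisymmetric up to an error $O(\ve\rho)$. Since $\|Z\|_{C^2}\le C\ve$, we have $U-U^0=O(\ve)$ in $C^1(\overline\DD)$. We extend this difference to a field of the same size supported in $\rho<2$. The resulting extension of $U$ satisfies $|\mathsf B_U|\le C\ve(1+\rho)$ and vanishes for $\rho\ge2c_1/\ve$. It is thus enough to prove
\begin{equation}\label{weight}
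\int_{6<\rho<2c_1/\ve}\rho\,|v|^2\le C\|v\|_{L^2}^2.
\end{equation}

For $\rho>2$ we have $v=-\nabla q$, with $q$ single-valued. Let $\bar q(s)$ be the mean of $q$ over the annulus $2<\rho<3$ in the normal plane at $s$. Put $\tilde q=\bar q+\tilde\chi(\rho)(q-\bar q)$, where $\tilde\chi=0$ for $\rho\le2$ and $\tilde\chi=1$ for $\rho\ge3$. The field $\tilde m=v+\nabla\tilde q$ is supported in $\rho\le3$ and satisfies $\PP\tilde m=v$. The Poincar\'e inequality in the annuli gives $\|\tilde m\|_{L^2}\le C\|v\|_{L^2}$.

The kernel of $\PP$ is the periodization of a kernel of size $|x-x'|^{-3}$. Let $b(s')$ be the $L^2$ norm of $\tilde m$ on the normal disc at $s'$. By \eqref{chord}, at a point with coordinates $s$ and $\rho\ge6$,
\[
|v|\le C\int_\R\frac{b(s')\,ds'}{(\rho+|s-s'|)^3}.
\]
By Young's inequality, the right-hand side has $L^2$ norm in $s$ at most $C\rho^{-2}\|\tilde m\|_{L^2}$. As $\int_6^\infty\rho\cdot\rho^{-4}\,\rho\,d\rho<\infty$, estimate \eqref{weight} follows.
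\end{proof}

\begin{proof}[Proof of Proposition \ref{group}]
Let $\xi(t)=e^{t\mathcal A}\xi(0)$ with $\xi(0)\in H^3$. We treat $t\ge0$; negative times are identical. Because the flow of $U$ acts isometrically, Duhamel's formula gives
\begin{equation}\label{duh}
|\xi(t)|_j\le|\xi(0)|_j+C\int_0^t\|v\|_{H^j(\DD)}\,dt',\qquad0\le j\le3.
\end{equation}
We call a quantity \emph{controlled} if it is at most $C\ve^{-C}e^{C\ve t}|\xi(0)|_3$. Time integrals of controlled quantities, and their convolutions with $e^{C\ve t}$, are controlled.

\emph{Step 1: the $L^2$ estimate.} Since $U$ preserves $\DD$ and the two-form $\omega$,
\[
m_t+\Lie_Um=1_\DD\,v\times\omega.
\]
The right-hand side is orthogonal to $v$. By Lemmas \ref{lie} and \ref{strain},
\[
\frac d{dt}\|v\|_{L^2}^2=2\int v\cdot m_t=-\int v\cdot\mathsf B_Uv\le C\ve\|v\|_{L^2}^2.
\]
Together with \eqref{duh} and a density argument, this yields
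\begin{equation}\label{L2}
\|e^{t\mathcal A}\|_{L^2\to L^2}\le C\ve^{-1}e^{C\ve t}.
\end{equation}

\emph{Step 2: tangential derivatives.} For $\beta=(\beta_1,\beta_2)$ with $|\beta|\le3$, let $\xi^\beta$ be obtained from $\xi$ by $\beta_1$ brackets with $U$ and $\beta_2$ brackets with $T$. Define $v^\beta$ on $\DD$ in the same way. Extend $U$ and $T$ to compactly supported fields that are bounded in $C^4$.

For $W=U$ or $W=T$ we have $\Lie_Wm=1_\DD[W,\xi]\times\omega$. Also $\Lie_Wv-[W,v]=(\nabla W+(\nabla W)^T)v$ contains no derivative of $v$. Iterating the first formula of Lemma \ref{lie}, we get
\begin{equation}\label{comm}
\big\|v^\beta-v[\xi^\beta]\big\|_{L^2(\DD)}\le C\sum_{|\beta'|<|\beta|}|\xi^{\beta'}|_0.
\end{equation}
As $U$ and $T$ commute, $\xi^\beta$ is a mild solution of
\[
\pp_t\xi^\beta=\mathcal A\xi^\beta+\big(v^\beta-v[\xi^\beta]\big).
\]
By \eqref{L2}, \eqref{comm} and induction on $|\beta|$, all the norms $|\xi^\beta|_0$ and $\|v^\beta\|_{L^2(\DD)}$ are controlled.

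The flux two-form of $v$ is closed in $\DD$, and so are its Lie derivatives. A closed $L^2$ two-form has a boundary trace in $H^{-1/2}$. Since $U$ and $T$ span the tangent planes of $\pp\DD$, the normal component $v_n$ is controlled in $H^{5/2}(\pp\DD)$.

\emph{Step 3: normal derivatives.} Suppose that $|\xi|_{j-1}$ is controlled, where $1\le j\le3$. Taking the divergence of the equation gives
\[
(\pp_t+U\cdot\nabla)\dv\xi=\xi\cdot\nabla\dv U.
\]
Hence $\|\dv\xi\|_{H^{j-1}}$ is controlled. In $\DD$ we have $\dv v=0$ and
\[
\curl v=\omega\cdot\nabla\xi-\xi\cdot\nabla\omega-\omega\dv\xi,
\]
where $\omega$ is a multiple of $T$. We apply the div--curl estimate \cite{bb}
\[
\|v\|_{H^j(\DD)}\le C\big(\|\curl v\|_{H^{j-1}(\DD)}+\|v_n\|_{H^{j-1/2}(\pp\DD)}+\|v\|_{L^2(\DD)}\big).
\]
Its constant is uniform, by localization to pieces of unit length. It bounds $\|v\|_{H^j(\DD)}$ by $C\|\pp_s\zeta\|_{H^{j-1}}$ plus a controlled quantity. Fourier series in $s$ and interpolation in $B$ give
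\[
\|\pp_s\zeta\|_{H^{j-1}}\le\ve\|\zeta\|_{H^j}+C\ve^{1-j}\big(\|\pp_s^j\zeta\|_{L^2}+\|\zeta\|_{L^2}\big).
\]
The last term is controlled by Step 2. Now \eqref{duh} and Gronwall's lemma show that $|\xi|_j$ is controlled. The case $j=3$ is the proposition.
\end{proof}

\section{Proof of Theorem \ref{teo2}}\label{s7}

By Lemma \ref{nonlin} and Picard's theorem, \eqref{ode} has a local solution in $H^3$. In the rotating frame we write it as $X_*+\xi$. It can be continued, and it remains a tube, as long as $|\xi|_3$ stays small. By \eqref{A},
\[
\xi_t=\mathcal A\xi+g+\xi\cdot\nabla g+\mathcal Q(\xi),\qquad|\mathcal Q(\xi)|_3\le C\ve^{-1}|\xi|_3^2.
\]
Rescaling costs only powers of $\ve$. So for small $\ve$,
\[
|\xi(0)|_3+|g|_3+\|g\|_{C^4}\le e^{-4\mu/\ve}.
\]
By Proposition \ref{group}, we can fix $c>0$ so that $\|e^{t\mathcal A}\|_{H^3\to H^3}\le C\ve^{-C}e^{\mu/2\ve}$ for $|t|\le c\ve^{-2}$. In this range, and as long as $|\xi|_3\le e^{-2\mu/\ve}$, Duhamel's formula gives
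\[
|\xi(t)|_3\le C\ve^{-C}e^{\mu/2\ve}e^{-4\mu/\ve}\le e^{-3\mu/\ve}.
\]
By continuity, the solution exists and satisfies this bound on the whole range. Returning to the original variables proves the theorem.\qed

\section{Proof of Theorem \ref{teo1}}\label{s8}

We use the original variables and keep $\ve$ fixed; until the last paragraph, constants may depend on it. Apply Theorem \ref{teo2} to a tube $X_0$ of class $C^\infty$. This gives a solution $X$ of \eqref{ode}, with velocity $u$, such that $X$ and $X_t$ are bounded in $C^{1,1/2}$. We smooth its vorticity across a very thin layer. It is enough to consider $0\le t\le c$.

For $0<\nu<\frac14$, let $\varrho_\nu(|y|)$ be smooth, nonincreasing and compactly supported in $B$. We take it constant for $|y|\le1-\nu$, with $\int_B\varrho_\nu\,dy=\pi$. Let $u^\nu$ be the solution whose initial vorticity is that of $X_0$ multiplied by $\varrho_\nu$. After subtracting a smooth columnar vortex with the same flux, the datum lies in every $H^j$. So $u^\nu$ exists and is $C^\infty$ as long as $\nabla u^\nu$ stays bounded \cite{mb}.

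Let $X^\nu(t)$ be $X_0$ composed with the flow of $u^\nu$. By Cauchy's formula,
\begin{equation}\label{cauchy}
\omega^\nu\circ X^\nu=\varrho_\nu\,\frac{4X^\nu_s}{\det\nabla X_0}.
\end{equation}
Let $\Theta$ stand for the pair $(\pp_\theta,\pp_s)$. For $\frac14\le\alpha\le\frac12$, put
\[
q^\nu_\alpha(t)=\|\Theta X^\nu\|_{C^\alpha}+{\rm Lip}(X^\nu)+{\rm Lip}\big((X^\nu)^{-1}\big).
\]

\emph{Step 1: a short-time bound.} We write $\varrho_\nu=\int_{1-\nu}^11_{|y|<r}\,|\varrho_\nu'(r)|\,dr$. This expresses $\omega^\nu$ as a superposition, of total weight at most $2$, of patches on the regions $X^\nu(\{|y|<r\})$. Their $C^{1,\alpha}$ character and the $C^\alpha$ norm of their vorticity are bounded in terms of $q^\nu_\alpha$.

Apply (P1) to each patch, after a partition of unity in $s$. Its velocity is continuous and $\Theta X^\nu$ is tangent to its boundary. So the derivatives of that velocity along $\Theta X^\nu$ have no jump. We obtain
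\begin{equation}\label{static}
\|\nabla u^\nu\|_{L^\infty}+\|\Theta X^\nu_t\|_{C^\alpha}+\|\nabla u^\nu\circ X^\nu\|_{C^\alpha(|y|\le1/2)}\le\Phi(q^\nu_\alpha),
\end{equation}
with an increasing function $\Phi$ independent of $\nu$ and $\alpha$. Hence, if $q^\nu_\alpha(t_1)\le A$, the solution continues with $q^\nu_\alpha\le2A$ for a time $t(A)>0$ independent of $\nu$ and $\alpha$.

\emph{Step 2: improving the bound.} Suppose that $q^\nu_\alpha$ is bounded on $[0,t_1]\subset[0,c]$, uniformly for small $\nu$, and let $\frac14\le\alpha'<\alpha$. The initial vorticities have the same flux, so $u^\nu(0)-u(0)\to0$ in $L^2$ over one period. Since $u$ is Lipschitz, the energy estimate gives $u^\nu-u\to0$ in $L^2$, uniformly on $[0,t_1]$.

By \eqref{static} and interpolation, $u^\nu\to u$ and $X^\nu\to X$ uniformly. Moreover
\[
\Theta X^\nu\to\Theta X,\qquad\Theta X^\nu_t\to\Theta X_t\qquad\text{in }C^{\alpha'},
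\]
and $\nabla u^\nu\circ X^\nu\to\nabla u\circ X$ uniformly on $|y|\le\frac12$.

On $\frac12\le|y|\le1$, the matrix $\nabla u^\nu$ has trace zero. Its antisymmetric part is given by \eqref{cauchy}, and it maps the two independent vectors $\Theta X^\nu$ to $\Theta X^\nu_t$. These data determine it, because a symmetric traceless matrix that vanishes on a plane is zero. Outside the tube, $\nabla u^\nu$ is harmonic and decays, so the maximum principle applies.

Therefore $\limsup_{\nu\to0}\|\nabla u^\nu\|_{L^\infty}$ is bounded on $[0,t_1]$ by a constant that depends only on the solution $X$ on $[0,c]$. This bounds the Lipschitz constants of the flow and of its inverse. We conclude that
\[
\limsup_{\nu\to0}q^\nu_{\alpha'}(t_1)<A,
\]
where $A$ depends only on $X$, and not on $t_1$, $\alpha$, $\alpha'$ or the bound we assumed.

\emph{Step 3: conclusion.} Take an integer $n\ge c/t(A)$. We alternate Steps 1 and 2 a total of $n$ times, lowering the exponent from $\frac12$ by $\frac1{4n}$ each time. It follows that for small $\nu$ the smooth solution $u^\nu$ exists on $[0,c]$, and that $X^\nu\to X$ and $X^\nu_s\to X_s$ uniformly. Choose $\nu$ so that both differences are at most $\ve^2$, and set $\omega_\ve=\omega^\nu$.

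Since $\det\nabla X_0=\ve^2(1+o(1))$, assertion (1) follows from \eqref{cauchy}, Theorem \ref{teo2} and Proposition \ref{approx}. The same results give, with constants independent of $\ve$ and uniformly for $|\tau|=L|t|\le cL$,
\[
X^\nu=Q_{-a^2\tau}\gamma_0+O(1/L),\qquad X^\nu_s=Q_{-a^2\tau}\gamma_0'+O(1/L).
\]
Finally, by \eqref{cauchy},
\[
\int_{\R^3}\omega_\ve\cdot\varphi\,dx=4\int_\R\int_B\varrho_\nu\,X^\nu_s\cdot\varphi(X^\nu)\,dy\,ds.
\]
As $4\int_B\varrho_\nu=4\pi$, assertion (2) follows.\qed

\end{document}
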